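\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\varep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Dahlberg's Theorem beyond Lipschitz Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine which moduli of continuity may replace the Lipschitz condition in Dahlberg's theorem on harmonic measure above a graph in $\R^{d+1}$, $d\ge 2$.
In one variable the condition can be dropped altogether: harmonic measure is still absolutely continuous and rectifiable, and the F. and M. Riesz theorem holds.
In two variables it cannot be weakened at all.
For H\"older exponents $\alpha_1\le\dots\le\alpha_d$ in the separate variables, the least possible dimension of harmonic measure is $d-1+\alpha_2$.
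For graphs with modulus of continuity $\eta$, harmonic measure is absolutely continuous with respect to the Hausdorff measure with gauge $r^{d-1}\eta(r)$, and this gauge is exact if $d\ge 3$.
The last result holds for every real symmetric elliptic operator with measurable $t$-independent coefficients.
It follows from an estimate for $t$-periodic coefficients whose constant does not depend on the period.
\end{abstract}

\section{Introduction}

Consider an operator $\mathcal{L}=-\text{div}(A\nabla)$ in $\R^{d+1}=\{X=(x,t)\in\R^d\times\R\}$, $d\ge2$, where the matrix $A$ is real, symmetric and measurable, and
\begin{equation}\label{ellipticity}
\mu|\xi|^2\le A(X)\xi\cdot\xi\le\mu^{-1}|\xi|^2\quad\text{for } X,\xi\in\R^{d+1}.
\end{equation}
Our subject is the $\mathcal{L}$-harmonic measure $\omega$ of the region
\begin{equation}\label{region}
D=\big\{(x,t):\ t>\psi(x)\big\},
\end{equation}
where $\psi:\R^d\to\R$ is continuous.
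If $\psi$ is Lipschitz and $\mathcal{L}=-\Delta$, Dahlberg's theorem \cite{D} states that $\omega$ and the surface measure $\HH^d$ are mutually absolutely continuous, with a Poisson kernel locally in $L^2$.
Jerison and Kenig \cite{JK81} extended this to $t$-independent coefficients.
Kenig and Shen \cite{KS}, following unpublished work of Dahlberg, treated coefficients that are periodic and square Dini continuous in $t$.
We ask how much of the Lipschitz condition is needed for absolute continuity, and what takes the place of $\HH^d$ when absolute continuity fails.

The starting point is the device used in \cite{KS} and in Dahlberg's argument reproduced there: a solution is compared with its vertical translate.
Since every region (\ref{region}) is mapped into itself by upward translations, this comparison requires no regularity of $\psi$.
We observe that translation defines a Markov operator on $\partial D$ which preserves harmonic measure with pole at infinity, and that the values of the Green function above a boundary point are ergodic sums for this operator.
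Hopf's maximal ergodic theorem then controls all scales at once.
Two other arguments allow one variable to be free.
The first is geometric and uses big pieces of Lipschitz subdomains, in the spirit of David and Jerison \cite{DJ}.
The second rests on the fact that one derivative of a harmonic function is differentially subordinate to the others, in the sense of Burkholder \cite{B}.
The examples that prove sharpness use the screening effect of many thin obstacles, known from homogenization in perforated domains \cite{RT,CM}.

In the plane these questions are answered by conformal mapping.
Harmonic measure above any continuous graph is absolutely continuous with respect to length, and Makarov \cite{M} found the gauge for general simply connected domains.
In higher dimensions the F. and M. Riesz theorem fails for topological balls \cite{Z,Wu}, and harmonic measure can have dimension less than $d$ \cite{Wo}.
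For upper bounds on its dimension we refer to \cite{Bo,BJ}.
Extensions of Dahlberg's theorem to graphs with $\nabla\psi$ in BMO or in $L^p$, $p>d$ \cite{JK80,JK82}, and to chord-arc domains \cite{DJ}, concern boundaries of locally finite area.
The graphs considered here may have infinite area in every boundary ball, and $D$ need not satisfy the corkscrew or Harnack chain conditions.
For boundaries with lower regular content, Akman, Azzam and Mourgoglou \cite{AAM} related the absolutely continuous part of $\omega$ to the cone points.
The main point of Theorem \ref{free-theorem}(a) below is that the cone points have full measure.
Translations are also the basis of Savar\'e's proof of Besov regularity in Lipschitz domains \cite{S}, which has been extended to H\"older domains \cite{T}.
A non-endpoint dimension bound for graphs that are H\"older continuous in all variables can be read from estimates of that kind.
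Large-scale estimates for periodic operators with measurable coefficients in Lipschitz domains may be found in \cite{SZ}.

To state the results, write $x=(x_1,z)$ with $z\in\R^{d-1}$.
A point of $\partial D$ is a {\it cone point} if it is the vertex of a truncated open cone contained in $D$.
If $A$ and $\psi$ are $\mathbb{Z}^d$-periodic in $x$, we may regard $D$ as a subset of the cylinder $\mathbb{T}^d\times\R$, where $\mathbb{T}^d=\R^d/\mathbb{Z}^d$.
In that case $\omega^\infty$ denotes the limit of the harmonic measures $\omega^{(x,t)}$ as $t\to\infty$.

\begin{thm}\label{free-theorem}
Let $\mathcal{L}=-\Delta$. Suppose that $\psi$ is continuous and that, for some $M\ge1$,
\begin{equation}\label{partial-Lipschitz}
|\psi(x_1,z)-\psi(x_1,z')|\le M|z-z'|\quad\text{for all } x_1,z,z'.
\end{equation}

(a) The measure $\omega$ is carried by the set $\mathcal{K}$ of cone points, which is countably $d$-rectifiable, and $\omega$ and $\HH^d|_{\mathcal{K}}$ are mutually absolutely continuous.

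(b) If $\HH^d|_{\partial D}$ is locally finite, then $\omega$ and $\HH^d|_{\partial D}$ are mutually absolutely continuous.

(c) If $\psi$ is $\mathbb{Z}^d$-periodic, then $k=d\omega^\infty/d\HH^d$ satisfies $\HH^d\{k>\lambda\}\le CM\lambda^{-2}$ for $\lambda>0$, where $C$ depends only on $d$.
\end{thm}

By a {\it modulus} we mean a continuous, concave, nondecreasing function $\eta$ on $[0,\infty)$ that vanishes only at $0$.
Either $\eta(r)\le Cr$, in which case we call $\eta$ Lipschitz, or $\eta(r)/r\to\infty$ as $r\to0$.
Let $\mathcal{C}(\eta_1,\dots,\eta_d)$ be the class of functions $\psi$ with $|\psi(x+se_j)-\psi(x)|\le\eta_j(|s|)$ for all $x$, $s$ and $j$.

\begin{thm}\label{anisotropic-theorem}
Let $\mathcal{L}=-\Delta$.

(a) We have $\omega\ll\HH^d$ for every $\psi\in\mathcal{C}(\eta_1,\dots,\eta_d)$ if and only if at most one of the moduli $\eta_j$ fails to be Lipschitz.

(b) Let $\eta_j(r)=r^{\alpha_j}$ with $0<\alpha_1\le\dots\le\alpha_d\le1$.
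For every $\psi\in\mathcal{C}(\eta_1,\dots,\eta_d)$, the measure $\omega$ vanishes on sets of Hausdorff dimension less than $d-1+\alpha_2$.
For some $\psi$ in this class it is carried by a set of dimension $d-1+\alpha_2$.
\end{thm}

A {\it gauge} is a continuous nondecreasing function $\varphi$ on $[0,\infty)$ that vanishes only at $0$.
We write $\HH^\varphi$ for the Hausdorff measure formed with the sums $\sum\varphi(r_i)$ over coverings by balls of radii $r_i$.
We say that $\psi$ has modulus $\eta$ if $|\psi(x)-\psi(y)|\le\eta(|x-y|)$.

\begin{thm}\label{gauge-theorem}
Let $A$ be independent of $t$, let $\eta$ be a modulus and let $\varphi$ be a gauge. If
\begin{equation}\label{gauge-condition}
\liminf_{r\to0}\frac{\varphi(r)}{r^{d-1}\eta(r)}>0,
\end{equation}
then $\omega\ll\HH^\varphi$ for every $\psi$ with modulus $\eta$.
If $d\ge3$, condition (\ref{gauge-condition}) is also necessary for this conclusion, for each such $A$.
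If $d=2$, it is necessary after $\varphi(r)$ is multiplied by $\log(2+\eta(r)/r)$.
\end{thm}

Thus $\omega\ll\HH^{d-1+\alpha}$ above every $C^\alpha$ graph.
In contrast with Makarov's theorem, no iterated logarithm appears.
The sufficiency of (\ref{gauge-condition}) is the limiting case of the following estimate for the operators of \cite{KS}, in which no smoothness of $A$ is assumed.

\begin{thm}\label{periodic-theorem}
Let $A$ and $\psi$ be $\mathbb{Z}^d$-periodic in $x$.
Suppose that $A(x,t+\varep)=A(x,t)$ for some $\varep>0$ and that $\psi$ has modulus $\eta$.
Then, for any open balls $B_i$ with radii $r_i$,
\begin{equation}\label{periodic-estimate}
\omega^\infty\Big(\bigcup_iB_i\Big)\le C\Big\{\sum_i r_i^{d-1}\big(r_i+\eta(r_i)+\varep\big)\Big\}^{1/2},
\end{equation}
where $C$ depends only on $d$ and $\mu$.
\end{thm}

The assertions on absolute continuity and dimension are local (Lemma \ref{localization-lemma}).
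For the Laplacian they therefore apply to any domain that is locally of the stated form.
We point out three limitations.
The quantitative estimates are proved only for boundaries periodic in $x$.
In $\R^3$ the gauge is determined only up to a logarithmic factor, although Theorem \ref{anisotropic-theorem} is sharp there too.
Finally, we prove nothing about the Neumann and regularity problems in these domains.

Theorem \ref{periodic-theorem} is proved in Section 3, and Theorem \ref{free-theorem} in Sections 4 and 5.
The examples are constructed in Section 6.
Section 7 contains the proofs of Theorems \ref{anisotropic-theorem} and \ref{gauge-theorem}.

\section{Notations and Preliminaries}

We write $e$ for the unit vector in the $t$ direction. Balls are open.
Note that a modulus satisfies $\eta(Kr)\le K\eta(r)$ for $K\ge1$.

\medskip

\noindent{\bf Harmonic measure.}

The measure $\omega_D^X$ is the law of the point at which the diffusion generated by $-\mathcal{L}$, started at $X$, leaves $D$.
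Its null sets do not depend on $X$ if $D$ is connected.
We will use the following standard facts.
If $\Omega\subset D$, then
\begin{equation}\label{monotonicity}
\omega_\Omega^X(E)\le\omega_D^X(E)\quad\text{for } E\subset\partial\Omega\cap\partial D.
\end{equation}
For a Borel set $E\subset\partial D$,
\begin{equation}\label{zero-one}
\sup_{X\in D}\omega_D^X(E)\in\{0,1\}.
\end{equation}
If domains $D_j$ increase to $D$ and the exit time from $D$ is finite, then $\omega_{D_j}^X\to\omega_D^X$ weakly.

\begin{lemma}\label{localization-lemma}
Let $D$, $D'$ be domains and $U$ an open set with $D\cap U=D'\cap U$.
Suppose that the operators used in $D$ and $D'$ agree in $U$.
Then $\omega_D$ and $\omega_{D'}$ have the same null sets in $\partial D\cap U$.
\end{lemma}

\begin{proof}
Let $E\subset\partial D\cap U$ and $\omega_D^X(E)>0$.
A path that leaves $D$ at a point of $E$ stays in $D\cap U$ from some rational time until its exit.
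By the Markov property, $\omega^Y_{D\cap U}(E)>0$ for some $Y$.
Hence $\omega_{D'}^Y(E)>0$ by (\ref{monotonicity}).
\end{proof}

\begin{remark}\label{folding-remark}
{\rm
Let $\sigma:\R\to[-\frac14,\frac14]$ be the $1$-periodic, $1$-Lipschitz function equal to the identity on $[-\frac14,\frac14]$.
Then $\psi(\sigma(x_1),\dots,\sigma(x_d))$ is periodic, agrees with $\psi$ near $0$, and inherits each of the continuity conditions in the Introduction.
We may also extend $A$ periodically in $x$ from $(-\frac12,\frac12)^d$.
By Lemma \ref{localization-lemma} and translation, it is enough to prove absolute continuity and lower bounds for the dimension when $A$ and $\psi$ are periodic in $x$.
}
\end{remark}

\noindent{\bf Star-like domains.}

Let $\Omega\subset B(X^*,K\rho)$ be an open set that is star-like with respect to every point of $B(X^*,\rho)$.
Then $\Omega$ is a Lipschitz domain whose character depends only on $K$ and $d$.
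For the Laplacian, Dahlberg's theorem \cite{D} gives that $\omega_\Omega$ and $\HH^d|_{\partial\Omega}$ have the same null sets, and that
\begin{equation}\label{Dahlberg}
E\subset\partial\Omega,\ \ \HH^d(E)\ge\gamma\rho^d\quad\Longrightarrow\quad\omega_\Omega^{X^*}(E)\ge c(\gamma,K,d)>0.
\end{equation}
For $\beta\ge2$, let $(u)^*(P)=\sup\{u(Y):Y\in\Omega,\ |Y-P|\le\beta\,\text{dist}(Y,\partial\Omega)\}$.
If $u\ge0$ is harmonic in $\Omega$, the estimate of Hunt and Wheeden \cite{HW} (see also \cite{JK82}) gives
\begin{equation}\label{Hunt-Wheeden}
\lambda\,\omega_\Omega^{X^*}\big\{(u)^*\ge\lambda\big\}\le C(\beta,K,d)\,u(X^*).
\end{equation}

\medskip

\noindent{\bf The Green function with pole at infinity.}

Let $A$ and $\psi$ be periodic in $x$, and let $A$ have period $\varep$ in $t$.
We work on $\mathbb{T}^d\times\R$ and assume for the moment that $\psi$ is smooth.
Let $\chi$ be the periodic corrector, so that $p=t+\chi$ is a solution on the whole cylinder.
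The function $\chi$ is bounded and continuous, and it does not depend on $t$ if $A$ does not.
The flux
$$
a=\int_{\mathbb{T}^d}A\nabla p\cdot e\,dx
$$
is independent of $t$. It equals the mean of $A\nabla p\cdot\nabla p$, so $a\ge\mu$.

Using $p$ as a barrier, we see that the maximum principle holds for bounded solutions in $D$.
Each $f\in C(\partial D)$ is therefore the boundary value of a unique bounded solution $u_f$.
By Harnack's inequality on the cross sections, the oscillation of $u_f$ over $\{t\ge T\}$ decays exponentially in $T$.
So does its energy, by Caccioppoli's inequality.
The probability measure $\omega^\infty$ is given by
$$
\int f\,d\omega^\infty=u_f(\infty):=\lim_{t\to\infty}u_f(x,t).
$$
We define $g=(p-u_p)/a$ in $D$ and $g=0$ outside $D$.
This function is continuous, and it is a positive solution in $D$ with flux $1$.

\begin{lemma}\label{Riesz-lemma}
If $f\in W^{1,2}(\mathbb{T}^d\times\R)$ is continuous and has compact support, then
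\begin{equation}\label{Riesz}
\int f\,d\omega^\infty=-\int A\nabla g\cdot\nabla f\,dX.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $f$ is smooth. Let $u=u_f$, and let $\zeta(t)$ decrease linearly from $1$ to $0$ on $[T,T+1]$, with $T$ large.
Test the equation for $g$ with $(f-u)\zeta$ and the equation for $u$ with $g\zeta$.
Since $A$ is symmetric, we obtain
$$
\int A\nabla g\cdot\nabla f\,dX=\int\big(uA\nabla g-gA\nabla u\big)\cdot\nabla\zeta\,dX.
$$
The right-hand side tends to $-u(\infty)$ as $T\to\infty$.
\end{proof}

\begin{remark}\label{approximation-remark}
{\rm
If $\psi$ is only continuous, $\omega^\infty$ is defined by the same limit.
By Harnack's inequality it has the same null sets as $\omega^X$.
Mollifying $\psi$ and adding small constants, we obtain smooth $\psi_j$ that decrease uniformly to $\psi$ and satisfy the same continuity conditions.
The convergence as $t\to\infty$ is uniform in $j$, so $\omega_j^\infty\to\omega^\infty$ weakly.
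Consequently, an upper bound for $\omega^\infty$ on open sets need only be proved for smooth $\psi$.
}
\end{remark}

\section{Translation estimates}

In this section $A$ and $\psi$ are periodic in $x$. We begin with the maximal inequality.

\begin{lemma}\label{maximal-lemma}
Suppose that $A$ has period $\varep$ in $t$ and that $\psi$ is smooth.
Then $g(X+\varep e)\ge g(X)$ for all $X$, and for $\lambda>0$,
\begin{equation}\label{maximal-estimate}
\omega^\infty\Big\{P\in\partial D:\ \sup_{n\ge1}\frac{g(P+n\varep e)}{n\varep}>\lambda\Big\}\le\frac{1}{\mu\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
The function $v=g(\cdot+\varep e)-g$ is a bounded solution in $D$ with nonnegative boundary values.
Hence $v\ge0$. Also,
$$
\int v\,d\omega^\infty=v(\infty)=\varep/a.
$$
For $f\in C(\partial D)$ set $Tf(P)=u_f(P+\varep e)$.
The operator $T$ is positive and $T1=1$.
By periodicity, $u_{Tf}=u_f(\cdot+\varep e)$. It follows that
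$$
T^nf(P)=u_f(P+n\varep e)\quad\text{and}\quad\int Tf\,d\omega^\infty=\int f\,d\omega^\infty.
$$
Taking $f=v-\lambda\varep$, we obtain
$$
S_n(P):=\sum_{j=0}^{n-1}T^jf(P)=g(P+n\varep e)-\lambda n\varep.
$$

We now repeat Garsia's proof \cite{G} of Hopf's theorem.
Let $S^*=\max_{0\le n\le N}S_n$, where $S_0=0$, and let $E=\{S^*>0\}$.
Since $S_n=f+TS_{n-1}$, we have $S^*\le f+TS^*$ on $E$. Therefore
$$
\int_Ef\,d\omega^\infty\ge\int S^*\,d\omega^\infty-\int TS^*\,d\omega^\infty=0.
$$
This gives $\lambda\varep\,\omega^\infty(E)\le\varep/a$, and we let $N\to\infty$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{periodic-theorem}.}
We may assume that $\psi$ is smooth and that $r_i\le1/20$ for all $i$.
Let $P\in\partial D$ and $r\le1/10$.
Let $h$ be the least multiple of $\varep$ with $h\ge4r+\eta(4r)$.
Then $B(P+he,4r)\subset D$.
We use (\ref{Riesz}) with Caccioppoli's inequality, then the monotonicity of $g$, and then Harnack's inequality. This yields
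$$
\omega^\infty(B(P,r))\le Cr^{d-1}\sup_{B(P,2r)}g\le Cr^{d-1}\sup_{B(P+he,2r)}g\le Cr^{d-1}g(P+he).
$$
Let $E_\lambda$ be the set in (\ref{maximal-estimate}).
If $B_i$ contains a point $P\in\partial D\setminus E_\lambda$, we take $r=2r_i$ and find
$$
\omega^\infty(B_i)\le C\lambda\,r_i^{d-1}\big(r_i+\eta(r_i)+\varep\big).
$$
The other balls meet $\partial D$ only in $E_\lambda$. Hence
$$
\omega^\infty\Big(\bigcup_iB_i\Big)\le\frac{1}{\mu\lambda}+C\lambda\sum_ir_i^{d-1}\big(r_i+\eta(r_i)+\varep\big),
$$
and (\ref{periodic-estimate}) follows by minimizing in $\lambda$.
\qed

\medskip

The next lemma is a finite difference form of the Rellich identity.
A subscript on $D$, $g$ or $\omega^\infty$ refers to the graph with the same subscript.

\begin{lemma}\label{energy-lemma}
Let $A$ be independent of $t$, and let $\psi$, $\psi_1$ be smooth with $\psi\le\psi_1\le\psi+h$.
Then $w=g-g_1$ satisfies
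\begin{equation}\label{energy}
\int A\nabla w\cdot\nabla w\,dX=\int w\,d\omega_1^\infty\le\frac h\mu,
\end{equation}
and for $f$ as in Lemma \ref{Riesz-lemma},
\begin{equation}\label{difference}
\int f\,d\omega^\infty-\int f\,d\omega_1^\infty=-\int A\nabla w\cdot\nabla f\,dX.
\end{equation}
\end{lemma}

\begin{proof}
Identity (\ref{difference}) follows from (\ref{Riesz}).
The function $w$ vanishes outside $D$ and is a bounded solution in $D_1$.
Take $f=w\zeta$, with $\zeta$ as in the proof of Lemma \ref{Riesz-lemma}, and let $T\to\infty$.
This gives the equality in (\ref{energy}), both sides being equal to $w(\infty)$.
Since $D+he\subset D_1$, the maximum principle gives $g(\cdot-he)\le g_1$.
Thus $w\le g-g(\cdot-he)$, and the right-hand side tends to $h/a$ as $t\to\infty$.
\end{proof}

\begin{remark}\label{stability-remark}
{\rm
We record two consequences, for $A$ independent of $t$.
First, for any continuous periodic $\psi_1$ and $\psi_2$,
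\begin{equation}\label{stability}
\Big|\int f\,d\omega_1^\infty-\int f\,d\omega_2^\infty\Big|\le C\|\psi_1-\psi_2\|_\infty^{1/2}\,\|\nabla f\|_2,
\end{equation}
with $C=C(\mu)$.
For smooth graphs, compare both with $\psi_1+\|\psi_1-\psi_2\|_\infty$. The general case follows from Remark \ref{approximation-remark}.

Second, let $\psi$ and $q$ be smooth on $\mathbb{T}^d$.
Apply (\ref{stability}) to $\psi$ and $\psi+h$, with $f=q(x)(1-|t-\psi(x)|/h)_+$, and let $h\to0$.
We recover the $L^2$ estimate of Jerison and Kenig,
\begin{equation}\label{L2-kernel}
\Big|\int q(x)\,d\omega^\infty\Big|\le C\big(1+\|\nabla\psi\|_\infty\big)\|q\|_{L^2(\mathbb{T}^d)},
\end{equation}
which extends to continuous $q$.
}
\end{remark}

\section{Cone points}

In this section we prove parts (a) and (b) of Theorem \ref{free-theorem}.
We assume that $\mathcal{L}=-\Delta$ and that $\psi$ satisfies (\ref{partial-Lipschitz}). No periodicity is needed.

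For a point $P$ and a ball $B$, let
$$
\Gamma(P,B)=\big\{(1-s)P+sY:\ Y\in B,\ 0<s\le1\big\}.
$$
A point $P\in\partial D$ belongs to $\mathcal{K}$ if and only if $\Gamma(P,B)\subset D$ for some ball $B$ with rational center and radius.
For fixed $B$ and $n$, the points $P\in\partial D$ with $|P|\le n$ and $\Gamma(P,B)\subset D$ form a compact set.
It lies on the boundary of the union of the corresponding cones, and this union is a bounded subdomain of $D$, star-like with respect to $B$.
Hence $\mathcal{K}$ is a countably $d$-rectifiable Borel set.
By Dahlberg's theorem and (\ref{monotonicity}),
\begin{equation}\label{easy-direction}
\HH^d|_{\mathcal{K}}\ll\omega.
\end{equation}

Condition (\ref{partial-Lipschitz}) enters through the following observation.
If a segment $I\times\{(z,t)\}$ lies in $D$, where $I$ is an open interval, then so does the open convex wedge
\begin{equation}\label{wedge}
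I\times\big\{(z',t'):\ t'-t>M|z'-z|\big\}.
\end{equation}
In particular, an endpoint of the segment that lies on $\partial D$ is a cone point.

Fix a Borel set $E_0$ with $\HH^d(E_0)=0$, and let
$$
u(X)=\omega_D^X(\mathcal{K}\setminus E_0).
$$
We first bound $u$ from below at points that face a wall.

\begin{lemma}\label{wall-lemma}
Let $Y=(y_1,z_0,t_0)$ and $B(Y,\rho)\subset D$.
Suppose that $\psi(s_0,z_0)\ge t_0+\rho$ for some $s_0$ with $|s_0-y_1|\le K\rho$.
Then $u(Y)\ge c(d,M,K)>0$.
\end{lemma}

\begin{proof}
By translation, dilation and reflection we may assume that $Y=0$, $\rho=1$ and $s_0>0$.
Let $\Sigma=\{(z,t):|(z,t)|<1/(4M)\}$.
For $(z,t)\in\Sigma$ we have $\psi(s_0,z)>3/4>t$, while $(s,z,t)\in B(0,1)\subset D$ for $0\le s\le1/2$. Hence
$$
b(z,t)=\min\{s\ge0:\ \psi(s,z)\ge t\}
$$
lies in $(1/2,K]$, and $P(z,t)=(b(z,t),z,t)$ belongs to $\partial D$.
The wedge (\ref{wedge}) with $I=(0,b(z,t))$ lies in $D$ and has $P(z,t)$ in its closure.
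It contains the ball $B^*$ with center $X^*=(1/4,0,1)$ and radius $1/(4M)$.
Thus
$$
\Omega=\bigcup_{(z,t)\in\Sigma}\Gamma\big(P(z,t),B^*\big)
$$
is a subdomain of $D\cap B(0,K+2)$, star-like with respect to $B^*$.

The points $P(z,t)$ form a Borel subset $E$ of $\partial\Omega\cap\mathcal{K}$.
Since $E$ projects onto $\Sigma$, we have $\HH^d(E\setminus E_0)\ge c$.
By (\ref{Dahlberg}) and (\ref{monotonicity}), $u(X^*)\ge c$.
Finally, $D$ contains all upward translates of $B(0,1)$, so Harnack's inequality gives $u(0)\ge c\,u(X^*)$.
\end{proof}

\begin{lemma}\label{lower-lemma}
We have $u\ge c(d,M)>0$ in $D$.
\end{lemma}

\begin{proof}
It suffices to bound $u(0)$, assuming that $0\in D$ and $\text{dist}(0,\partial D)=1$.
Let $s_0\in[-1,1]$ be the first coordinate of a nearest boundary point.
Then $\psi(s_0,0)\ge-M-1$.
On $\Sigma=\{x:|x|\le1/2\}$ we have $\psi<-1/2$.

Suppose first that $\psi\le-M-3$ on $\Sigma$.
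Lemma \ref{wall-lemma} applies at $Y=-(M+2)e$ with $\rho=1/2$ and $K=2$.
Harnack's inequality in $\{|x|<1/2,\ t>-M-3\}$ then gives $u(0)\ge c$.

In the remaining case let $S=M+2$, and define
$$
\psi^*(x)=\max_{y\in\Sigma}\big\{\psi(y)-S|x-y|\big\}\quad\text{for } x\in\Sigma.
$$
This function is $S$-Lipschitz, $\psi^*\ge\psi$, and $-2S-1\le\psi^*<-1/2$. The domain
$$
\Omega=\big\{(x,t):\ |x|<1/2,\ \psi^*(x)<t<3S\big\}\subset D
$$
is star-like with respect to $B(X^*,1/4)$, where $X^*=2Se$.
Divide the graph of $\psi^*$ over $\{|x|\le1/4\}$ into the part $E_1$ where $\psi^*=\psi$ and the rest $E_2$.
By (\ref{Dahlberg}),
\begin{equation}\label{two-parts}
\omega_\Omega^{X^*}(E_1)+\omega_\Omega^{X^*}(E_2)\ge c.
\end{equation}
Since $E_1\subset\mathcal{K}$ and $\omega_\Omega(E_0)=0$, the first term is at most $u(X^*)$.

Let $P=(x,\psi^*(x))\in E_2$, where $x=(x_1,z)$.
The maximum defining $\psi^*(x)$ is attained at a point $y$ with $r=|x-y|\in(0,3/4]$.
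By (\ref{partial-Lipschitz}),
$$
\psi(y_1,z)\ge\psi(y)-Mr=\psi^*(x)+2r.
$$
Let $Y=P+re$ and $\rho=r/(4S)$. Then $B(Y,\rho)\subset\Omega$, and Lemma \ref{wall-lemma} applies at $Y$ with $K=4S$.
Hence $(u)^*\ge c$ on $E_2$, where the maximal function is taken in $\Omega$ with $\beta=4S$.
By (\ref{Hunt-Wheeden}), the second term in (\ref{two-parts}) is at most $Cu(X^*)$.
Therefore $u(X^*)\ge c$, and $u(0)\ge c$ by Harnack's inequality.
\end{proof}

\noindent{\bf Proof of Theorem \ref{free-theorem}, parts (a) and (b).}
By Lemma \ref{lower-lemma}, the set $\partial D\setminus(\mathcal{K}\setminus E_0)$ has harmonic measure at most $1-c$ from every pole.
By (\ref{zero-one}) it is a null set.
As $E_0$ was arbitrary, $\omega\ll\HH^d|_{\mathcal{K}}$. Together with (\ref{easy-direction}), this proves (a).

For (b) we must show that $\HH^d(\partial D\setminus\mathcal{K})=0$.
By the coarea inequality \cite[Theorem 7.7]{Ma}, the graph of $\psi(\cdot,z)$ has locally finite length for a.e.\ $z$.
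Hence $\partial\psi/\partial x_1$ exists and is finite at a.e.\ $x$.
In view of (\ref{partial-Lipschitz}), $(x,\psi(x))\in\mathcal{K}$ for every such $x$.

Fix a boundary point, which we take to be $0$, and let $r>0$.
For $M|z|<s<r$, follow the polygonal path with successive vertices
$$
(0,z,s),\quad(s,z,s),\quad(s,z,-s),\quad(0,z,-s).
$$
It starts in $D$ and ends outside $D$.
Its first point on $\partial D$ is either the endpoint of a segment in $D$ parallel to the $x_1$ axis, or the point $(s,z,\psi(s,z))$.
Thus for a.e.\ $(z,s)$ the path meets $\mathcal{K}\cap B(0,2r)$.
The Lipschitz map $(x_1,z,t)\mapsto(z,\max(|x_1|,|t|))$ sends the whole path to $(z,s)$. It follows that
$$
\HH^d\big(\mathcal{K}\cap B(0,2r)\big)\ge cr^d.
$$
So $\mathcal{K}$ has positive lower density at every point of $\partial D$.
On the other hand, $\HH^d|_{\mathcal{K}}$ is locally finite, and its density therefore vanishes $\HH^d$-a.e.\ outside $\mathcal{K}$ \cite[Theorem 6.2]{Ma}.
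This proves (b).
\qed

\section{Weak $L^2$ estimates for the Poisson kernel}

In this section $\mathcal{L}=-\Delta$, and $\psi$ is continuous and periodic.

\begin{lemma}\label{content-lemma}
Suppose that $\psi$ satisfies (\ref{partial-Lipschitz}). Then for any balls $B_i$ with radii $r_i$,
\begin{equation}\label{content}
\omega^\infty\Big(\bigcup_iB_i\Big)\le C\Big\{M\sum_ir_i^d\Big\}^{1/2},
\end{equation}
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
We may assume that $\psi$ is smooth, that $r_i\le1/10$ and that each $B_i$ meets $\partial D$.
Write $\nabla g=(F_1,F')$, where $F'=(\nabla_zg,v)$ and $v=\partial g/\partial t$.
These functions are harmonic and bounded in $D$, and $\nabla g\to e$ as $t\to\infty$.
On $\partial D$ we have $v\ge0$ and $\nabla_zg=-v\nabla_z\psi$.
By the maximum principle, $|\nabla_zg|\le Mv$ in $D$, so that
\begin{equation}\label{cone-gradient}
|F'|\le2Mv.
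\end{equation}
Since the Hessian of $g$ is symmetric and has trace zero,
\begin{equation}\label{subordination}
|\nabla F_1|^2=\sum_{j\ne1}(\partial_1\partial_jg)^2+\Big(\sum_{j\ne1}\partial_j^2g\Big)^2\le d\,|\nabla F'|^2.
\end{equation}

Choose $T>\max\psi+1$ so large that $|\nabla g-e|\le1$ on $\{t=T\}$.
Let $W_s$ be Brownian motion with generator $\Delta$, started with the uniform distribution on $\{t=T\}$, and let $\tau$ be its exit time from $D$.
The mean of a bounded harmonic function over $\{t=T\}$ equals its limit at infinity, so $W_\tau$ has law $\omega^\infty$.
The occupation density of $W$ before time $\tau$ is the Green potential of the initial distribution, namely $g-(t-T)_+$.
In particular, it is at most $g$.

Let $\lambda\ge4$, and let $\sigma$ be the first time at which $v(W_s)\ge\lambda$, or $|F_1(W_s)|\ge M\lambda$, or $s=\tau$.
Since $g$ has flux $1$, we have $\mathbb{E}\,v(W_\sigma)=1$.
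By It\^o's formula, (\ref{subordination}) and (\ref{cone-gradient}),
$$
\mathbb{E}\,F_1(W_\sigma)^2\le1+d\,\mathbb{E}\,|F'(W_\sigma)|^2\le1+4dM^2\lambda.
$$
Chebyshev's inequality now gives
\begin{equation}\label{bad-paths}
\mathbb{P}(\sigma<\tau)\le C/\lambda.
\end{equation}
Up to time $\sigma$ we have $|\nabla g(W_s)|\le\Lambda:=3M\lambda$.

Let $B$ be one of the balls, and $r$ its radius.
Choose a smooth $f\ge0$ supported in $2B$, with $f=1$ on $B$ and $|\nabla^jf|\le Cr^{-j}$ for $j\le2$.
Fix a smooth $\theta\ge0$ with $\theta(0)=1$ and $\theta=0$ on $[1,\infty)$, and let
$$
\Theta=f\cdot\theta\big(g/(\Lambda r)\big).
$$
Then $\Theta=1$ on $B\cap\partial D$, and $\Theta$ is supported in $2B\cap\{g\le\Lambda r\}$.
As $g$ is harmonic, $|\Delta\Theta|\le Cr^{-2}$ at the points of $D$ where $|\nabla g|\le\Lambda$. Therefore
$$
\aligned
\mathbb{P}(\sigma=\tau,\ W_\tau\in B)&\le\mathbb{E}\,\Theta(W_\sigma)=\mathbb{E}\int_0^\sigma\Delta\Theta(W_s)\,ds\\
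&\le\frac{C}{r^2}\int_{2B\cap\{g\le\Lambda r\}}g\,dX\le CM\lambda r^d.
\endaligned
$$
In view of (\ref{bad-paths}), the left-hand side of (\ref{content}) is at most $C/\lambda+CM\lambda\sum_ir_i^d$.
This bound is trivial for $\lambda<4$, so we may minimize over all $\lambda>0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{free-theorem}, part (c).}
By (\ref{content}), $\omega^\infty(E)^2\le CM\HH^d(E)$ for every Borel set $E$.
For $E=\{k>\lambda\}$ we also have $\lambda\HH^d(E)\le\omega^\infty(E)\le1$. The two inequalities give the assertion.
\qed

\medskip

The precise dependence on $M$ in (\ref{content}) allows us to pass to other moduli in $z$.

\begin{lemma}\label{single-scale-lemma}
Suppose that $|\psi(x_1,z)-\psi(x_1,z')|\le\eta(|z-z'|)$ for a modulus $\eta$.
If $U$ is a union of $n$ balls of radius $r$, then
\begin{equation}\label{single-scale}
\omega^\infty(U)\le C\big\{n\,r^{d-1}(r+\eta(r))\big\}^{1/2},
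\end{equation}
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
We may assume that $\psi$ is smooth and $r\le1/10$.
Let $\psi_1$ be obtained by mollifying $\psi$ in $z$ at scale $r$ and adding $\eta(r)$.
Then $\psi\le\psi_1\le\psi+2\eta(r)$, and $\psi_1$ satisfies (\ref{partial-Lipschitz}) with $M=1+C\eta(r)/r$.
Let $f=(1-\text{dist}(\cdot,U)/r)_+$.
It vanishes outside the doubled balls, and $\|\nabla f\|_2^2\le Cnr^{d-1}$.
By (\ref{stability}) and Lemma \ref{content-lemma},
$$
\omega^\infty(U)\le\int f\,d\omega_1^\infty+C\big\{nr^{d-1}\eta(r)\big\}^{1/2}\le C\big\{Mnr^d\big\}^{1/2}.
$$
\end{proof}

\section{Singular harmonic measures}

Throughout this section $A$ is independent of $t$ and periodic in $x$, and $\eta$ is a modulus with $\eta(r)/r\to\infty$ as $r\to0$.
Fix $m\in\{2,\dots,d\}$ and write $x'=(x_1,\dots,x_m)$. For small $r$ let
$$
\gamma(r)=\begin{cases}r^{m-2}&\text{if } m\ge3,\\ 1/\log(\eta(r)/r)&\text{if } m=2,\end{cases}
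\qquad\Phi_m(r)=r^{d-m+1}\gamma(r)\,\eta(r).
$$
Thus $\Phi_m(r)=r^{d-1}\eta(r)$ for $m\ge3$, and $\Phi_2(r)=r^{d-1}\eta(r)/\log(\eta(r)/r)$.

\begin{thm}\label{example-theorem}
Let $\varphi$ be a gauge with $\liminf_{r\to0}\varphi(r)/\Phi_m(r)=0$.
Then there exists a periodic $\psi=\psi(x')$ with modulus $\eta$ for which $\omega^\infty$ is carried by a set of $\HH^\varphi$ measure zero.
\end{thm}

The idea is to cover a smooth graph with needles that are dense enough to absorb most of the harmonic measure, but thin enough to have small $\varphi$-content.

\begin{lemma}\label{needle-lemma}
Let $\varphi$ be as in Theorem \ref{example-theorem}, let $\psi_0(x')$ be smooth and periodic, and let $0<\kappa<1$.
There exist a smooth periodic function $b(x')$ with modulus $\kappa\eta$ and $0\le b\le\kappa$, and finitely many balls $B_i$ with radii $r_i$, such that $\sum_i\varphi(r_i)\le\kappa$ and the harmonic measure for $\psi=\psi_0+b$ satisfies
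$\omega^\infty(\bigcup_iB_i)>1-\kappa$.
\end{lemma}

\begin{proof}
We write $C_0$ for constants that depend only on $d$, $\mu$ and $\psi_0$.
We will choose $N\ge1$ large and then $r$ small. Let $H=\kappa\eta(r)$.
For small $r$ we can choose $s$, with $1/s$ an integer, such that
\begin{equation}\label{spacing}
2^{-m}\gamma(r)H^2N^{-2}\le s^m\le\gamma(r)H^2N^{-2}.
\end{equation}
As $r\to0$, both $s/r$ and $H/r$ tend to infinity, and $H\to0$.
We may thus assume that $s\ge8r$ and $r\le H\le\kappa$, and also that $s\le\eta(r)$ if $m=2$.

Let $\theta\in C_0^\infty(\{|x'|<3\})$ satisfy $0\le\theta\le1$, $|\nabla\theta|\le1$, and $\theta=1$ on the unit ball. Define
$$
b(x')=H\sum_{j\in\mathbb{Z}^m}\theta\Big(\frac{x'-sj}{r}\Big).
$$
The terms have disjoint supports. By the concavity and monotonicity of $\eta$,
$$
|b(x')-b(y')|\le H\min\big(1,|x'-y'|/r\big)\le\kappa\,\eta(|x'-y'|).
$$

We apply Lemma \ref{energy-lemma} to $\psi=\psi_0+b$ and $\psi_1=\psi_0+H$. Let
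$$
V(x,h)=w\big(x,\psi_0(x')+h\big)\quad\text{on }\mathbb{T}^d\times[0,H].
$$
Then $V=0$ when $h=0$, and also when $x'$ is within distance $r$ of $s\mathbb{Z}^m$.
Consider functions on an $m$-dimensional cube of side $s$ that vanish on the central ball of radius $r$.
For them the Poincar\'e inequality $\|q\|_2^2\le K\|\nabla q\|_2^2$ holds with $K=Cs^mr^{2-m}$ if $m\ge3$, and with $K=Cs^2\log(s/r)$ if $m=2$ \cite[Chapter 14]{Mz}.
In both cases $K\le Cs^m/\gamma(r)\le CH^2/N^2$. Hence
$$
\int_{\mathbb{T}^d}V(x,H)^2\,dx\le2\|V\|_2\|\partial_hV\|_2\le C_0\frac HN\|\nabla w\|_2^2.
$$
Combining this with the equality in (\ref{energy}) and with (\ref{L2-kernel}) for $\psi_1$, we obtain
$$
\mu\|\nabla w\|_2^2\le\int w\,d\omega_1^\infty\le C_0\Big(\frac HN\Big)^{1/2}\|\nabla w\|_2.
$$
Thus $\|\nabla w\|_2^2\le C_0H/N$.

Now take $f=(1-|t-\psi_0(x')|/H)_+$ in (\ref{difference}).
This function equals $1$ on the graph of $\psi_0$ and vanishes on $\partial D_1$, and $\|\nabla f\|_2^2\le C_0/H$. It follows that
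$$
\omega^\infty\{t=\psi_0(x')\}\le C_0N^{-1/2}.
$$
We fix $N$ so that the right-hand side is less than $\kappa$.

The rest of $\partial D$ lies in the $s^{-m}$ sets $\{|x'-sj|\le3r,\ \psi_0\le t\le\psi_0+H\}$.
Each of them is covered by $C_0Hr^{m-d-1}$ balls of radius $r$.
For these balls, (\ref{spacing}) gives
$$
\sum_i\varphi(r_i)\le C_0\frac{N^2}{\gamma(r)H^2}\,Hr^{m-d-1}\varphi(r)=\frac{C_0N^2}{\kappa}\cdot\frac{\varphi(r)}{\Phi_m(r)}.
$$
By assumption, this is at most $\kappa$ for some arbitrarily small values of $r$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{example-theorem}.}
Start with $\psi_0=0$ and $\kappa_1=1/2$.
Given $\psi_{n-1}$ and $\kappa_n$, Lemma \ref{needle-lemma} provides $\psi_n=\psi_{n-1}+b_n$ and a union of balls $U_n$ with $\omega_n^\infty(U_n)>1-\kappa_n$.
Choose $f_n\in C_0^\infty(U_n)$ with $0\le f_n\le1$ and $\int f_n\,d\omega_n^\infty>1-\kappa_n$.
Then choose $\kappa_{n+1}\le\kappa_n/2$ so small that
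$$
C(2\kappa_{n+1})^{1/2}\|\nabla f_n\|_2\le\kappa_n,
$$
where $C$ is the constant in (\ref{stability}).

Since $\sum_n\kappa_n\le1$, the limit $\psi=\sum_nb_n$ has modulus $\eta$.
Moreover, $\|\psi-\psi_n\|_\infty\le2\kappa_{n+1}$, so (\ref{stability}) gives $\omega^\infty(U_n)\ge1-2\kappa_n$.
By the Borel--Cantelli lemma, $\omega^\infty$ is carried by $\bigcup_j\bigcap_{n\ge j}U_n$.
Each intersection has coverings with $\sum_i\varphi(r_i)$ arbitrarily small, so this set has $\HH^\varphi$ measure zero.
\qed

\section{Proof of Theorems \ref{anisotropic-theorem} and \ref{gauge-theorem}}

Harmonic measure on the cylinder is the image of the harmonic measure of the periodic domain in $\R^{d+1}$.
We may therefore pass freely between the two when discussing null sets.

\medskip

\noindent{\bf Proof of Theorem \ref{anisotropic-theorem}.}
If at most one modulus is not Lipschitz, we may assume that it is $\eta_1$. Then Theorem \ref{free-theorem}(a) gives $\omega\ll\HH^d$.
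If neither $\eta_1$ nor $\eta_2$ is Lipschitz, the same is true of the modulus $\eta=\min(\eta_1,\eta_2)$, and
$$
\frac{r^d}{\Phi_2(r)}=\frac{r}{\eta(r)}\log\frac{\eta(r)}{r}\to0\quad\text{as } r\to0.
$$
Theorem \ref{example-theorem} with $m=2$ gives a function $\psi(x_1,x_2)$ in $\mathcal{C}(\eta_1,\dots,\eta_d)$ for which $\omega$ is carried by an $\HH^d$ null set.
This proves (a).

To prove the lower bound in (b), we may assume by Remark \ref{folding-remark} that $\psi$ is periodic.
Lemma \ref{single-scale-lemma} then applies with $\eta(r)=Cr^{\alpha_2}$.
Let $\dim E<\beta<d-1+\alpha_2$.
For every $J$ we can cover $E$ by balls with radii $2^{-j}$, $j\ge J$, using at most $2^{j\beta}$ balls of radius $2^{-j}$.
By (\ref{single-scale}),
$$
\omega^\infty(E)\le C\sum_{j\ge J}2^{-j(d-1+\alpha_2-\beta)/2},
$$
which tends to $0$ as $J\to\infty$.
Note that only continuity in $x_1$ was used.

If $\alpha_2=1$, the bound is attained by $\psi=0$.
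If $\alpha_2<1$, we apply Theorem \ref{example-theorem} with $m=2$, $\eta=\min(\eta_1,\eta_2)$, and $\varphi(r)=r^{d-1+\alpha_2}|\log r|^{-2}$ for small $r$.
The resulting set has dimension at most $d-1+\alpha_2$, and equality holds by the lower bound.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{gauge-theorem}.}
For the sufficiency we may assume that $A$ and $\psi$ are periodic in $x$.
Estimate (\ref{periodic-estimate}) holds for every $\varep>0$.
We apply it to finite families of balls, let $\varep\to0$, and then pass to countable families.
Since $\eta(r)\ge\eta(1)r$ for $r\le1$, we obtain
$$
\omega^\infty\Big(\bigcup_iB_i\Big)^2\le C\sum_ir_i^{d-1}\eta(r_i)\quad\text{whenever all } r_i\le1.
$$
Under (\ref{gauge-condition}) this implies $\omega^\infty\ll\HH^\varphi$.

Suppose now that the stated necessary condition fails.
If $\eta$ is Lipschitz, then $\liminf_{r\to0}\varphi(r)/r^d=0$. A hyperplane is then $\HH^\varphi$ null, and we take $\psi=0$.
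Otherwise, let $\widetilde A$ be the periodic extension of $A$ from $Q=(-\frac12,\frac12)^d$.
Theorem \ref{example-theorem} with $m=d$ gives a function $\psi$ with modulus $\eta$ such that the harmonic measure $\widetilde\omega$ for $\widetilde A$ is carried by an $\HH^\varphi$ null set $E$.
A path started in $D\cap(Q\times\R)$ descends below $\min\psi$ within $Q\times\R$ with positive probability.
Hence $\widetilde\omega(E\cap(Q\times\R))>0$.
By Lemma \ref{localization-lemma}, $\omega(E)>0$.
\qed

\end{document}
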